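\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\pres}[2]{\langle {#1}\mid {#2}\rangle}
\newcommand{\gp}[1]{\langle {#1}\rangle}
\newcommand{\ncl}[1]{\langle\!\langle {#1}\rangle\!\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{frontmatter}
\title{Coherence, subgroup separability, and local quasiconvexity for one-relator products with a proper power relator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=(A*B)/\ncl{W^m}$ be a one-relator product of arbitrary countable groups, where either $m\geq 7$, or $m\geq 4$ and no letter of $W$ has order two. We prove that every finitely generated subgroup of $G$ is relatively quasiconvex, that $G$ is coherent if and only if $A$ and $B$ are, and that $G$ is subgroup separable if and only if $A$ and $B$ are. Earlier coherence theorems for one-relator products require either locally indicable factors or an exponent that grows with the length of $W$. It follows that the cyclically presented group $G_n(w^m)$ is coherent and subgroup separable for every $n$, every $w$, and every $m\geq 7$. Neither bound on $m$ can be lowered without losing one of the conclusions, and coherence fails for each $m\leq 5$, even among cyclically presented groups.
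\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec:intro}

Let $w$ be a word in $x_0,\ldots,x_{n-1}$ and let $\theta$ raise every subscript by one, modulo $n$. The words $\theta^i(w)$ are the relators of the \emph{cyclically presented group} $G_n(w)$. Adjoining an element $t$ of order $n$ that induces $\theta$, and substituting $x_i=t^ixt^{-i}$ in $w$ to obtain a word $W$, one arrives at the \emph{shift extension}
\[E_n(w)=\pres{t,x}{t^n,W},\]
which contains $G_n(w)$ with index $n$. In this way questions about cyclic presentations become questions about \emph{one-relator products}
\begin{equation}\label{eqn:G}
G=(A*B)/\ncl{W^m},\qquad W=a_1b_1\cdots a_kb_k .
\end{equation}
Here $k,m\geq1$, the \emph{factors} $A,B$ are countable groups, and the \emph{letters} $a_i\in A$, $b_i\in B$ are nontrivial.

Coherence is the property that all finitely generated subgroups are finitely presented. A subgroup is \emph{separable} if it is closed in the profinite topology, and a group is \emph{subgroup separable} if all of its finitely generated subgroups are separable. A hyperbolic group is \emph{locally quasiconvex} if all of its finitely generated subgroups are quasiconvex. Bogley and Williams~\cite{BW} proved coherence and subgroup separability for the cyclically presented groups whose shift extension has a relator of the form $y^rt^jy^{-s}t^{-j}$. They also showed that $G_8(x_0x_1x_3)$ and $G_4(x_0x_1x_0^{-1}x_1^{-1})$ have neither property. Behind these results lies the general question of when a one-relator product inherits the two properties from its factors.

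Work on the coherence of~(\ref{eqn:G}) has followed two lines. The first restricts the factors. One-relator groups were shown to be coherent by Louder and Wilton~\cite{LW20} and Wise~\cite{Wise22} when $m\geq2$, and by Jaikin-Zapirain and Linton~\cite{JL} in general; Linton~\cite{Linton} has since studied their local quasiconvexity. The coherence theorems were extended to locally indicable factors by Howie and Short~\cite{HS} for $m\geq 2$, and by Jaikin-Zapirain, Linton and S\'anchez-Peralta~\cite{JLS} for $m=1$. Local indicability excludes all torsion from the factors, and so excludes every shift extension with $n\geq2$.

The second line allows any factors but ties the exponent to the word. Building on the perimeter method of McCammond and Wise~\cite{MW05}, Mart\'inez-Pedroza and Wise~\cite{MPW} proved that if $m$ exceeds three times the length of $W$ then finitely generated subgroups of $G$ are relatively quasiconvex, and $G$ is coherent when its factors are.

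We show that an absolute bound on $m$ suffices, whatever the factors and the word. Some bound beyond $m\geq2$ is needed.

\begin{example}[A cube relator that destroys subgroup separability]\label{ex:cube}
Let $G=\pres{a,b}{a^3,b^3,(abab^{-1})^3}$ and put $x=ba$, $y=a^{-1}xa$, $z=a^{-2}xa^2$. Then $b=xa^{-1}$, and $abab^{-1}$ is conjugate to $x^3a^{-1}$ in $\Z_3*\Z_3$. So $G$ is a split extension by $\gp{a}$ of
\[\pres{x,y,z}{xyz,\ x^3y^3z^3}\cong\pres{x,y}{x^2y^2x^{-1}y^{-1}x^{-1}y^{-1}}.\]
With $u=x$ and $v=yxy^{-1}$, this is the ascending HNN extension of the free group $\gp{u,v}$ given by $u\mapsto v$, $v\mapsto v^{-1}u^2$. Thus $\gp{u,v}$ is conjugate to its proper subgroup $\gp{u^2,v}$. The two have the same image in every finite quotient, so $G$ is not subgroup separable.
\end{example}

\begin{definition}
The one-relator product~(\ref{eqn:G}) is \emph{admissible} if one of the following holds:
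\begin{enumerate}
\item[(I)] $m\geq 7$;
\item[(II)] $m\geq4$ and no letter of $W$ has order two.
\end{enumerate}
\end{definition}

Howie~\cite{Howie89,Howie90} proved that if $m\geq4$ then $A$ and $B$ embed in $G$ and $W$ has order $m$ in $G$. We regard the factors as subgroups of $G$.

\begin{maintheorem}\label{thm:coherent}
Let $G$ be an admissible one-relator product of $A$ and $B$. Then:
\begin{enumerate}
\item[(a)] $G$ is hyperbolic relative to $\{A,B\}$, and every finitely generated subgroup of $G$ is relatively quasiconvex;
\item[(b)] $G$ is coherent if and only if $A$ and $B$ are coherent;
\item[(c)] if $A$ and $B$ are hyperbolic and locally quasiconvex, then so is $G$.
\end{enumerate}
\end{maintheorem}

The relative hyperbolicity in (a) is a routine consequence of small cancellation theory; what is new concerns the subgroups. Our second result determines which finitely generated subgroups are separable.

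\begin{maintheorem}\label{thm:separable}
Let $G$ be an admissible one-relator product of residually finite groups $A$ and $B$. A finitely generated subgroup $H$ is separable in $G$ if and only if, for every $g\in G$, the subgroups $g^{-1}Hg\cap A$ and $g^{-1}Hg\cap B$ are separable in $A$ and $B$ respectively. In particular $G$ is residually finite, and $G$ is subgroup separable if and only if $A$ and $B$ are.
\end{maintheorem}

Residual finiteness was known under the $C'(1/6)$ condition, by work of Einstein and Ng~\cite{EN}. For cyclic presentations the two theorems give the following.

\begin{maincorollary}\label{cor:cyclic}
Let $w$ be a cyclically reduced word in $x_0,\ldots,x_{n-1}$. Suppose that $m\geq7$, or that $m\geq4$ and no two cyclically consecutive letters of $w$ have subscripts differing by $n/2$ (which is automatic for odd $n$). Then $G_n(w^m)$ and its shift extension are hyperbolic, locally quasiconvex, coherent, and subgroup separable.
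\end{maincorollary}

For instance, both of the negative examples from~\cite{BW} become coherent and subgroup separable when their relators are replaced by fourth powers. The next corollary covers the generalized triangle groups $\pres{a,b}{a^p,b^q,W^m}$ with $m\geq7$, and those with $m\geq4$ and $p,q$ odd.

\begin{maincorollary}\label{cor:finite}
An admissible one-relator product of two finite groups is hyperbolic, locally quasiconvex, subgroup separable, virtually special, and virtually free-by-cyclic.
\end{maincorollary}

The Euclidean triangle groups $\pres{a,b}{a^2,b^3,(ab)^6}$ and $\pres{a,b}{a^3,b^3,(ab)^3}$ show that neither (I) nor (II) can be weakened in Theorem~\ref{thm:coherent}(a),(c). Example~\ref{ex:cube} shows that (II) cannot be weakened in Theorem~\ref{thm:separable}. For coherence, each bound is within one of the best possible.

\begin{maintheorem}\label{thm:sharp}
Let $W=\prod_{j=1}^{100}\big((ab)^jab^{-1}\big)$. The group $\pres{a,b}{a^p,b^3,W^m}$ is incoherent if $p=2$ and $m\leq5$, or if $p=3$ and $m\leq2$. Moreover, there is a word $w$ such that $G_6(w^m)$ is incoherent for every $m\leq5$.
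\end{maintheorem}

Theorem~\ref{thm:sharp} and the last assertion of Corollary~\ref{cor:finite} use the recent preprint~\cite{FLS}. Nothing else depends on it.

As in~\cite{MW05,MPW}, we enlarge a complex carrying a subgroup by repeatedly attaching missing two-cells, and the problem is to show that this stops. We do so by an Euler characteristic count, in the spirit of Wise's $W$-cycles conjecture and its proofs~\cite{HW,LW17}. Those proofs rest on invariant orders, which our factors need not possess. However, along a path that does not branch, all copies of the relator read the same letters, and there they can be compared using the combinatorics of the word $W$ alone. Under (I) we compare them lexicographically, a device familiar from critical factorizations of words~\cite{CP}. Under (II) we use a stacking~\cite{LW17} over the free group on the letters. Extremal positions in a relator were also used by Duncan and Howie~\cite{DH}, and the small cancellation condition that we obtain under (II) goes back to Collins and Perraud~\cite{CoP}.

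Replacing $W$ by a root preserves admissibility. In Sections~\ref{sec:structure}--\ref{sec:separable} we therefore fix one of (I), (II) and work with the following notation:
\begin{equation}\label{eqn:notation}
\left.
\begin{aligned}
&F=A*B,\quad N=\ncl{W^m}_F,\quad G=F/N\ \text{admissible},\quad\\
&W\ \text{is not a proper power and has length}\ \ell=2k,\\
&h=m\ell/2.
\end{aligned}
\right\}
\end{equation}

Section~\ref{sec:structure} places marks on the copies of the relator and records the small cancellation theory that we need. Section~\ref{sec:subgroups} counts the marks and proves Theorem~\ref{thm:coherent}. Section~\ref{sec:separable} treats separability, first for finite factors and then in general, and proves Theorem~\ref{thm:separable} and the two corollaries. Section~\ref{sec:small} proves Theorem~\ref{thm:sharp} and describes the cases that remain.

\section{The Structure of the Group $G$}\label{sec:structure}

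Let $T$ be the tree whose edges are the elements $f\in F$, where $f$ joins the vertices $fA$ and $fB$. The group $F$ acts freely and transitively on the edges. A \emph{segment} is a finite reduced path $P$ in $T$, and $|P|$ is its number of edges. If $f,fc$ are consecutive edges of a reduced path, the \emph{turn} between them has \emph{label} $c$. Reversing the turn inverts its label.

The edges $1,a_1,a_1b_1,\ldots$ lie on the axis $L$ of $W$, whose labels spell $W$ periodically. A \emph{line} is a translate of $L$, with no preferred direction. Each edge lies on at most $\ell$ lines. The stabilizer of $L$ is either $\gp{W}$ or an infinite dihedral group containing $\gp{W}$ with index two. In the second case a reflection reverses a turn of $L$, so some letter has order two. For a line $\Lambda=fL$ put $r_\Lambda=fW^mf^{-1}$. This element is well defined up to inversion and translates $\Lambda$ through $2h$ edges.

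A \emph{piece} is a nontrivial segment that is a single edge or lies on two distinct lines. Two lines with $\ell+1$ edges in common share $\ell$ consecutive turns, so by periodicity they coincide. Hence
\begin{equation}\label{eqn:piece}
|P|\leq\ell\quad\text{for every piece }P.
\end{equation}

In the next lemma, each \emph{mark} belongs to a line and sits on an edge of that line.

\begin{lemma}\label{lem:marks}
There are an $F$-invariant set of marks and a number $\mu\in\{1,2\}$ with the following properties.
\begin{enumerate}
\item[(a)] Any $\ell$ consecutive edges of a line carry exactly $\mu$ marks of that line.
\item[(b)] If $P$ is a piece, then the lines containing $P$ have altogether at most two marks on $P$.
\item[(c)] Under \textup{(II)}, $\mu=2$ and a line containing a piece $P$ has at most one mark on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (I). Order the letters of $W^{\pm1}$ arbitrarily. If $e$ is a directed edge of a line $\Lambda$, let $\rho(\Lambda,e)$ be the infinite sequence of labels read along $\Lambda$ after $e$. There are finitely many such sequences; let $\omega$ be the lexicographically least. The marks are the pairs $(\Lambda,e)$ with $\rho(\Lambda,e)=\omega$. Since $W$ is not a proper power, $\ell$ consecutive edges of $\Lambda$ carry at most one of its marks in each direction. This gives (a).

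Suppose that $\Lambda,\Lambda'$ both contain $P$ and have marks $(\Lambda,e)$, $(\Lambda',e')$ on $P$ that point the same way, with $e$ equal to or before $e'$. Let $u$ be the word read from $e$ to $e'$. Then
\[u\,\rho(\Lambda,e')=\rho(\Lambda,e)=\omega\leq\rho(\Lambda',e)=u\,\omega .\]
Thus $\rho(\Lambda,e')\leq\omega$, and so $\rho(\Lambda,e')=\omega=\rho(\Lambda',e')$. The two lines therefore share a ray and are equal. By~(\ref{eqn:piece}), $e=e'$. So there is at most one mark for each direction of $P$, proving (b).

Now assume (II). Let $\Omega$ be a bouquet of circles with one circle for each pair $\{c,c^{-1}\}$ of letters of $W^{\pm1}$, its two directions being labelled $c$ and $c^{-1}$. Map the circle $\gp{W}\backslash L$ to $\Omega$ by sending midpoints of edges to the vertex and each turn around the circle bearing its label. This loop is immersed and is not a proper power. By a lemma of Louder and Wilton~\cite{LW17}, every such loop has a stacking, that is, a lift to an embedding in $\Omega\times\mathbb{R}$. The $\ell$ edges of $\gp{W}\backslash L$ thereby receive distinct heights. As the stabilizer of $L$ is $\gp{W}$, translation gives every line a height at each of its edges, and distinct lines through an edge have distinct heights there. Mark each line at the edges where its height is greatest and at those where it is least. Then (a) holds with $\mu=2$.

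Two lines that share a turn give disjoint paths above the same directed circle of $\Omega$, so their order is the same at both edges of the turn. The lines containing $P$ thus have the same order at every edge of $P$. Only the highest can have a mark of the first kind on $P$, and only the lowest a mark of the second kind. With~(\ref{eqn:piece}) this proves (b). It also proves (c) when $P$ lies on two lines, and (c) is clear for a single edge because $\ell\geq2$.
\end{proof}

Put $\nu=3\mu$ under (I) and $\nu=3$ under (II). Let $S$ be a segment of a line $\Lambda$ that is a concatenation of at most three pieces. Then
\begin{equation}\label{eqn:three}
|S|<h,\quad\text{and $S$ carries at most $\nu$ marks of $\Lambda$.}
\end{equation}
Under (I) this holds because $|S|\leq3\ell$. Under (II) it holds because $S$ carries at most three marks, which forces $|S|<2\ell$. Under (II) every piece is shorter than $\ell$, so in both cases
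\begin{equation}\label{eqn:two}
|P|+|P'|<h\quad\text{for any pieces }P,P'.
\end{equation}
A segment $Q$ of $\Lambda$ is an \emph{outer segment} of $\Lambda$ if it extends to a segment $QS$ of $\Lambda$ of length $2h$, where $S$ is trivial or a concatenation of at most three pieces. By periodicity this does not depend on the direction of $Q$. By~(\ref{eqn:three}), $|Q|>h>|S|$.

Howie's theorem implies that $N$ acts freely on $T$ and meets the stabilizer of $\Lambda$ in $\gp{r_\Lambda}$. Form a two-complex $X$ from the graph $X^1=N\backslash T$ by attaching, for each $N$-orbit of lines, one two-cell along the cycle $\gp{r_\Lambda}\backslash\Lambda$. Then $X$ is simply connected and $G$ acts on it. The pieces of $X$, in the sense of small cancellation theory, lift to pieces in $T$. So $X$ satisfies $C(7)$ by~(\ref{eqn:three}).

We use the following theorem of McCammond and Wise~\cite[Theorem~9.4]{MW02}. A \emph{shell} of a disc diagram is a two-cell whose boundary consists of a subpath of the boundary cycle and at most three interior arcs. A minimal area disc diagram in a $C(6)$ complex is a single vertex, or a single two-cell, or a ladder, or has at least three spurs and shells in total. A ladder is a chain of two-cells and edges in which only consecutive members meet; each of its two ends is a spur or a shell with at most one interior arc.

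Call a reduced path in $X^1$ \emph{taut} if its lifts to $T$ contain no outer segment. Geodesics are taut.

\begin{lemma}\label{lem:taut}
\begin{enumerate}
\item[(a)] A nontrivial taut path is not closed.
\item[(b)] Let $p,q$ be distinct taut paths with the same endpoints. Then $|p|\leq2h|q|$. Moreover, some two-cell has boundary $q_1^{-1}p_1\pi$, where $p_1,q_1$ are subpaths of $p,q$ starting at the point where $p$ and $q$ first diverge, and $\pi$ is trivial or a piece.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A minimal diagram for such a path is neither a vertex nor a single two-cell, so it has at least two spurs or shells. One of them does not have the base point in the interior of its boundary subpath. This gives a backtrack or an outer segment in the path.

(b) Delete the common initial and terminal subpaths. By (a), what remains of each path is nontrivial. A minimal diagram for $pq^{-1}$ has no spurs, and each shell has one of the two endpoints in the interior of its boundary subpath. So the diagram is a single two-cell or a ladder running from one endpoint to the other. Its first two-cell is the required one. Every two-cell is bounded by a subpath of $p$, a subpath of $q$, and at most two interior arcs, and the subpath of $q$ is nontrivial because $p$ is taut. Every edge of $p$ lies on a two-cell or on $q$. Hence $|p|\leq2h|q|$.
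\end{proof}

Let $K\leq F$ and let $U$ be a $K$-invariant subtree of $T$. Call the pair $(K,U)$ \emph{closed} if $r_\Lambda\in K$ for every line $\Lambda$ that has an outer segment in $U$. Such a line is the axis of an element of $K$, so it lies in $U$. Write $\C$ for the set of these lines and $N_K$ for the normal subgroup of $K$ generated by the $r_\Lambda$ with $\Lambda\in\C$. Let $Y\subseteq X$ consist of the image of $U$ and the two-cells given by $\C$.

\begin{lemma}\label{lem:closed}
Let $(K,U)$ be closed.
\begin{enumerate}
\item[(a)] If $g\in N$ and both $u$ and $gu$ are vertices of $U$, then $g\in N_K$. Hence $K\cap N=N_K$ and $Y^1=N_K\backslash U$.
\item[(b)] The complex $Y$ is simply connected, and $Y^1$ is quasi-isometrically embedded in $X^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use induction on the distance from $u$ to $gu$. If it is zero then $g=1$. Otherwise, by Lemma~\ref{lem:taut}(a), the segment $[u,gu]\subseteq U$ contains an outer segment $Q$ of a line $\Lambda\in\C$. Let $r=r_\Lambda^{\pm1}$ translate $\Lambda$ against the direction of $Q$. Then $rgu\in U$, and $rgu$ is closer to $u$ than $gu$ is, because $2h-|Q|<|Q|$. So $rg\in N_K$.

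(b) By (a), $\pi_1(Y^1)=N_K$, which is killed by the two-cells of $Y$. A geodesic of $Y^1$ lifts to $U$. It is taut, since a line with an outer segment in the lift lies in $U$ and would provide a shortcut. Now apply Lemma~\ref{lem:taut}(b).
\end{proof}

Lemma~\ref{lem:closed} is the usual ``no missing shells'' criterion; compare~\cite{MW05,MPW}.

\section{Finitely Generated Subgroups of $G$}\label{sec:subgroups}

Theorem~\ref{thm:coherent} will follow from the next result.

\begin{theorem}[Finite Cores]\label{thm:core}
With the notation~(\ref{eqn:notation}), let $H\leq G$ be finitely generated and let $\Delta$ be a finite subtree of $T$. Then there is a closed pair $(K,U)$ such that $K$ is finitely generated, $K$ maps onto $H$, $\Delta\subseteq U$, and $K\backslash U$ is finite.
\end{theorem}

We first construct the pair. Choose a finitely generated $K_0\leq F$ that maps onto $H$, and a $K_0$-invariant subtree $U_0\supseteq\Delta$ having a finite number $d\geq1$ of orbits of edges. Put $\C_0=\emptyset$. Given $K_i$ and $U_i$, consider all lines that have an outer segment in $U_i$. Let $K_{i+1}$ be generated by $K_i$ and the elements $r_\Lambda$ of these lines. Let $\C_{i+1}$ be the set of $K_{i+1}$-translates of these lines, and put
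\[U_{i+1}=K_{i+1}U_0\cup\bigcup_{\Lambda\in\C_{i+1}}\Lambda .\]
Each generator of $K_{i+1}$ preserves $U_i$ or a line of $\C_{i+1}$ meeting $U_i$, so $U_{i+1}$ is connected. Each edge lies on finitely many lines, so by induction $K_i$ has finitely many orbits on $\C_i$ and on the edges of $U_i$. A line that first acquires an outer segment in $U_i$, and is not in $\C_i$, has that segment covered by $K_iU_0$ and other lines. So, also by induction:
\begin{itemize}
\item[($*$)] every $\Lambda\in\C_i$ has an outer segment, each edge of which lies in $K_iU_0$ or on a line of $\C_i$ other than $\Lambda$.
\end{itemize}
Let $K$, $U$, $\C$ be the unions of these increasing sequences. Then $(K,U)$ is closed, $\C$ is its set of lines, and $K$ maps onto $H$.

Fix $i$. A \emph{branch vertex} is a vertex of $U_i$ outside $K_iU_0$ whose valence in $U_i$ is at least three. An \emph{arc} is a maximal segment of $U_i$ whose edges and interior vertices lie outside $K_iU_0$ and whose interior vertices have valence two. By ($*$), every line of $\C_i$ periodically meets $K_iU_0$ or a branch vertex. So the arcs partition the edges of $U_i$ outside $K_iU_0$. A line of $\C_i$ that contains one edge of an arc contains the whole arc.

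Give an orbit of arcs or of branch vertices the weight $1/|P|$, where $P$ is the stabilizer in $K_i$ of a representative and $1/\infty=0$. Give the orbit of $\Lambda\in\C_i$ the weight $1/|\mathrm{Stab}_{K_i}(\Lambda):\gp{r_\Lambda}|$, which is at least $1/(2m)$. Let $\lambda_i$ be the total weight of $\C_i$. Let $\lambda_i^*$ be the total weight of those lines that have at least three marks on some one arc.

\begin{lemma}\label{lem:count}
For every $i$ we have $(\mu m-6)\lambda_i\leq 2d+(\nu-2)\lambda_i^*$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be the total weights of the arcs and the branch vertices. We first show that $\alpha\leq3\lambda_i$.

Let $N_i$ be generated by the $r_\Lambda$ with $\Lambda\in\C_i$, and put $\Gamma=K_i/N_i$. Attach to $N_i\backslash U_i$ one two-cell for each $N_i$-orbit in $\C_i$. The result is a simply connected $\Gamma$-complex. Since $K_i=N_iK_0$, the image of $K_iU_0$ in this complex equals the image of $U_0$, and so is connected. The homology relative to this image therefore vanishes in degrees zero and one. This gives an exact sequence of $\mathbb{C}\Gamma$-modules
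\[C_2\longrightarrow C_1\longrightarrow C_0\longrightarrow0,\]
where $C_2,C_1,C_0$ have as bases the two-cells, the images of the arcs, and the images of the branch vertices. The functor $\mathrm{Hom}_{\mathbb{C}\Gamma}(-,\ell^2\Gamma)$ turns it into an exact sequence $0\to C^0\to C^1\to C^2$ of Hilbert $\Gamma$-modules. The maps are bounded because there are finitely many orbits of cells. An orbit with stabilizer $P\leq\Gamma$ contributes the subspace of $\ell^2\Gamma$ on which $P$ acts by the orientation character of the cell. This subspace has von Neumann dimension $1/|P|$, which is the weight of the orbit. Additivity of dimension~\cite[Chapter~1]{Lueck} now gives
\[\alpha\leq\beta+\lambda_i .\]
The group $K_i$ acts freely on directed arcs, with $2\alpha$ orbits, and at least $3\beta$ of these orbits start at branch vertices. So $3\beta\leq2\alpha$, and therefore $\alpha\leq3\lambda_i$.

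Now count the marks of the lines of $\C_i$. The group $K_i$ acts freely on them, with $\mu m\lambda_i$ orbits. By Lemma~\ref{lem:marks}(b) an edge carries at most two marks, so at most $2d$ orbits of marks sit on $K_iU_0$. The others sit on arcs. Allowing two marks for each arc accounts for at most $2\alpha\leq6\lambda_i$ orbits.

It remains to count the excess on arcs with three or more marks. By Lemma~\ref{lem:marks}(b) such an arc is not a piece, so it lies on just one line $\Lambda$. Let $Q$ be the outer segment of $\Lambda$ given by ($*$), with complement $S$. The arc has no edge in a $\gp{r_\Lambda}$-translate of $Q$, so it lies in a $\gp{r_\Lambda}$-translate of $S$. By~(\ref{eqn:three}), the total excess on $\gp{r_\Lambda}\backslash\Lambda$ is at most $\nu-2$. The excess therefore accounts for at most $(\nu-2)\lambda_i^*$ orbits. Altogether,
\[\mu m\lambda_i\leq 2d+6\lambda_i+(\nu-2)\lambda_i^*.\qedhere\]
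\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We show that $K$ has finitely many orbits on $\C$, which implies that $K\backslash U$ is finite.

The integer $(\mu m-6)-(\nu-2)$ equals $2m-7$ under (II). Under (I) it equals $2m-10$ if $\mu=2$ and $m-7$ if $\mu=1$. Whenever it is positive, Lemma~\ref{lem:count} gives $\lambda_i\leq2d$. Then $K_i$ has at most $4md$ orbits on $\C_i$ for every $i$, and so $K$ has at most $4md$ orbits on $\C$.

Suppose then that (I) holds with $m=7$ and $\mu=1$. Lemma~\ref{lem:count} gives $\lambda_i-\lambda_i^*\leq2d$, and an arc with three marks has length greater than $2\ell$. Define the arcs of $U$ as before, using $K$ in place of $K_i$. Call an arc \emph{long} if its length exceeds $2\ell$, and call $\Lambda\in\C$ \emph{loose} if it contains a long arc of $U$. If $\Lambda$ contains a long arc of $U_i$ for infinitely many $i$, then by periodicity one segment of length $2\ell+1$ lies in infinitely many of these arcs, so $\Lambda$ is loose. Thus a line that is not loose is counted by $\lambda_i-\lambda_i^*$ for all large $i$. It follows that the lines that are not loose form finitely many $K$-orbits.

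Let $Y$ be the simply connected $H$-complex of Lemma~\ref{lem:closed}, and call a two-cell of $Y$ loose if it comes from a loose line. A long arc lies on only one line, and as in Lemma~\ref{lem:count} it lies in a translate of the complement $S$ of any outer segment as in ($*$). Since $|S|\leq3\ell$, each loose two-cell $R$ has exactly one long arc. This arc is traversed once by $\partial R$ and by no other two-cell. Let $\partial'R$ be the complementary path in $\partial R$.

Remove the interiors of all loose two-cells and of their long arcs. This leaves an $H$-invariant deformation retract $Y'$ of $Y$, with finitely many orbits of two-cells. Choose a connected $H$-cocompact subcomplex $Z\subseteq Y'$ containing the image of $U_0$ and all two-cells of $Y'$. Then $Y'/Z$ is a simply connected graph, hence a tree. The \emph{level} of a vertex of $Y'$ is its distance from $Z$. A reduced path in $Y'$ first descends, then runs in $Z$, then ascends, where any of the three parts may be trivial.

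We claim that, for each loose $R$, the path $\partial'R$ contains an edge of $Z$ and all its vertices have level less than $2\ell$. Use induction on the least $i$ for which the $H$-orbit of $R$ comes from a line of $\C_i$. After translating $R$ we have
\[\partial'R=S_1QS_2,\qquad |Q|\geq4\ell,\qquad |S_1|+|S_2|<\ell,\]
where $Q$ is the image of an outer segment lying in $U_{i-1}$. Each edge of $Q$ lies in $Z$ or in $\partial'R'$ for an earlier loose two-cell $R'$. So all vertices of $Q$ have level less than $2\ell$. As $|Q|\geq4\ell$, it follows that $Q$ contains an edge of $Z$. Suppose that an endpoint $y$ of $Q$ has positive level. Then $y$ lies on $\partial'R'$ for an earlier loose $R'$. Both $Q$ and $\partial'R'$ reach $Z$, so both contain the descending path from $y$ to $Z$. This path is thus a piece, and $y$ has level at most $\ell$. Hence the vertices of $S_1$ and $S_2$ have level less than $2\ell$, and the claim is proved.

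Every two-cell of $Y$ therefore has an edge in $Z$. Since $Z$ is cocompact and each edge lies on finitely many two-cells, $K$ has finitely many orbits on $\C$ in this case too.

It remains to show that $K$ is finitely generated. As $K\backslash U$ is finite and edge stabilizers are trivial,
\begin{equation}\label{eqn:Kurosh}
K=F_0*P_1*\cdots*P_s,
\end{equation}
where $F_0$ is free of finite rank and the $P_j$ represent the vertex stabilizers~\cite[I.4.1]{DD}. By Lemma~\ref{lem:closed}, $H=K/\ncl{\mathcal R}$ for a finite set $\mathcal R$. Choose finitely generated subgroups $P_j'\leq P_j$ such that $K'=F_0*P_1'*\cdots*P_s'$ contains $K_0$ and $\mathcal R$, and put $H'=K'/\ncl{\mathcal R}$. Each $P_j'$ embeds in $H'$ because it embeds in $G$. So $H$ is obtained from $H'$ by amalgamating each $P_j$ along $P_j'$. But $H$ is generated by the image of $K_0$, which lies in $H'$. Hence $P_j=P_j'$ for every $j$.
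\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coherent}]
(a) By Lemma~\ref{lem:taut}(a), a nontrivial reduced closed path in $X$ can be shortened by pushing it across one two-cell. So $X$ satisfies a linear isoperimetric inequality and $X^1$ is hyperbolic. Since each edge lies on finitely many two-cells, it also follows that each edge lies on finitely many circuits of any given length; that is, $X^1$ is fine. The group $G$ acts freely and transitively on the edges, and the vertex stabilizers are the conjugates of $A$ and $B$. Thus $G$ is hyperbolic relative to $\{A,B\}$ in the sense of Bowditch~\cite{Bowditch}. By~\cite{MPWfine}, a subgroup is relatively quasiconvex if it acts cocompactly on a nonempty, connected, quasi-isometrically embedded subgraph of $X^1$. Theorem~\ref{thm:core} and Lemma~\ref{lem:closed} provide such a subgraph for every finitely generated $H$.

(b) If $A$ and $B$ are coherent, then the finitely generated groups $P_j$ in~(\ref{eqn:Kurosh}) are finitely presented, and hence so is $H=K/\ncl{\mathcal R}$. The converse holds because the factors embed.

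(c) A group that is hyperbolic relative to hyperbolic subgroups is hyperbolic~\cite{Osin}. Let $H\leq G$ be finitely generated. By Lemma~\ref{lem:closed}(a), the stabilizer in $H$ of a vertex of $Y$ is isomorphic to one of the $P_j$, and $\Delta$ may be chosen to contain any given vertex. So $H$ meets each conjugate of a factor in a finitely generated subgroup, which by hypothesis is undistorted in that conjugate. A finitely generated relatively quasiconvex subgroup with this property is undistorted in $G$~\cite{Hruska}, and hence quasiconvex.
\end{proof}

\section{Separable Subgroups of $G$}\label{sec:separable}

We begin with finite factors, for which we use the walls that Wise~\cite{Wise04} introduced for $B(6)$ complexes. Related cubulations of one-relator groups and products appear in~\cite{LaW,MS,Stucky}. Their hypotheses do not cover all admissible products, so we include the argument, which follows the pattern of~\cite{Wise04}.

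Two edges of $X$ are \emph{opposite} if they occur $h$ places apart in the boundary cycle of a two-cell. A \emph{wall} is a class of the equivalence relation that this generates. Every boundary cycle crosses a wall an even number of times, and $X$ is simply connected. So each wall is the set of edges between the two parts of a partition of the vertices.

\begin{lemma}\label{lem:walls}
The endpoints of a geodesic $\gamma$ in $X^1$ are separated by at least $|\gamma|/(2h)$ walls.
\end{lemma}

\begin{proof}
Identify $\gamma$ with a lift to $T$. It meets each line in at most $h$ edges. Call an edge of $\gamma$ \emph{good} if no other edge of $\gamma$ lies in its wall. It suffices to show that every edge of $\gamma$ lies in a subpath of length at most $h$ that contains a good edge.

Let $e$ be an edge of $\gamma\cap\Lambda$. Call $(e,\Lambda)$ a \emph{forward pair} if the segment of $\Lambda$ of length $h+1$ that begins with $e$, in the direction of $\gamma$, is a subpath of $\gamma$ followed by a piece. We may take that subpath to be all of $\gamma\cap\Lambda$ from $e$ onward. By~(\ref{eqn:three}) it is not a concatenation of two or fewer pieces. Define \emph{backward pairs} by reversing $\gamma$.

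We first show that an edge $e$ that is not good belongs to a forward or backward pair. By symmetry, suppose that a later edge of $\gamma$ lies in the wall of $e$, and let $e'$ be the first such edge. Choose a shortest chain of successively opposite edges from $e$ to $e'$, with $s$ steps, and lift it as follows. Let $e_0=e$ and let $v_0$ be its terminal vertex. Given $e_{i-1}$ and its endpoint $v_{i-1}$, let $\Lambda_i$ be the line through $e_{i-1}$ that corresponds to the $i$th step. Let $\tau_i=[v_{i-1},v_i]$ be the segment of $\Lambda_i$ of length $h-1$ leading away from $e_{i-1}$, and let $e_i$ be the next edge of $\Lambda_i$. Minimality gives $\Lambda_i\neq\Lambda_{i+1}$, so $e_i\cup(\tau_i\cap\tau_{i+1})$ is a piece.

Let $\sigma_i$ be what remains of $\tau_i$ when its overlaps with $\tau_{i-1}$ and $\tau_{i+1}$ are removed. The segment $e_{i-1}\tau_ie_i$ has length $h+1$ and is covered by $\sigma_i$ and two pieces. So $\sigma_i$ is nontrivial and is not a piece, and $\sigma=\sigma_1\cdots\sigma_s$ is the segment $[v_0,v_s]$. The line $\Lambda_i$ meets $\sigma$ in $\sigma_i$. Any other line contains no $\sigma_i$, so it meets $\sigma$ in at most two pieces. Hence the image of $\sigma$ is taut.

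This image ends at an endpoint of $e'$. Let $q$ be the subpath of $\gamma$ from $v_0$ to that endpoint. In $X$, the path $q$ uses none of $e_0,\ldots,e_{s-1}$. Suppose that $q\neq\sigma$. By Lemma~\ref{lem:taut}(b), some line contains a segment $q_1^{-1}p_1\pi$ of length $2h$, with $p_1\subseteq\sigma$, $q_1\subseteq q$, and $\pi$ trivial or a piece. As $|q_1|\leq h$, we have $|p_1\pi|\geq h$. By~(\ref{eqn:three}) the line must then be some $\Lambda_i$, with $p_1\subseteq\sigma_i$. Since $q_1$ does not cross $e_{i-1}$, the segment $q_1^{-1}p_1$ lies in $\tau_i$. This gives $|\pi|>h$, which is impossible. So $q=\sigma$, and $(e,\Lambda_1)$ is a forward pair.

Now let $\Lambda$ occur in a forward or backward pair, and put $P=\gamma\cap\Lambda$. Then $P$ is not a concatenation of two or fewer pieces. We finish by showing that $P$ contains a good edge. Suppose that it does not. Let $f$ be an edge of $P$ and $\Lambda'\neq\Lambda$. If $(f,\Lambda')$ is a backward pair, then the part of $\gamma\cap\Lambda'$ ending with $f$ is not a piece, so it is not contained in $P$. It therefore contains the initial part of $P$ ending with $f$, and that initial part is a piece. The same reasoning applies to forward pairs. So every edge $f$ of $P$ satisfies one of:
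\begin{enumerate}
\item[(L)] $(f,\Lambda)$ is a forward pair, or the initial part of $P$ ending with $f$ is a piece;
\item[(R)] $(f,\Lambda)$ is a backward pair, or the terminal part of $P$ beginning with $f$ is a piece.
\end{enumerate}
The first edge of $P$ cannot satisfy (R) and the last cannot satisfy (L). Hence $P=P_1P_2$, where the last edge of $P_1$ satisfies (L) and the first edge of $P_2$ satisfies (R). By (L), either $P_1$ is a piece or $|P_2|+|\pi|=h$ for some piece $\pi$. By (R), either $P_2$ is a piece or $|P_1|+|\pi'|=h$ for some piece $\pi'$. The paths $P_1,P_2$ are not both pieces. If exactly one is, then~(\ref{eqn:two}) is contradicted. If neither is, then $|\pi|+|\pi'|=2h-|P|\geq h$, again contradicting~(\ref{eqn:two}).
\end{proof}

\begin{theorem}[Finite Factors]\label{thm:finite}
With the notation~(\ref{eqn:notation}), if $A$ and $B$ are finite then $G$ is virtually special and subgroup separable.
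\end{theorem}

\begin{proof}
By Theorem~\ref{thm:coherent}(c), $G$ is hyperbolic and locally quasiconvex. It acts properly and cocompactly on $X$, with one orbit of walls. The stabilizer of a wall acts freely and transitively on the edges of that wall, and these edges form a connected, locally finite graph under the relation of being opposite. So the stabilizer is finitely generated, and hence quasiconvex. It follows that $G$ acts cocompactly on the CAT(0) cube complex dual to the walls~\cite{Sageev,HrW}. The action is proper by Lemma~\ref{lem:walls}. A hyperbolic group with such an action is virtually special~\cite{Agol}, and its quasiconvex subgroups are separable~\cite{HagW}.
\end{proof}

We pass to general factors by replacing them with finite quotients. This is the strategy of Dehn filling used in~\cite{AGM,MMP}. Here Theorem~\ref{thm:core} allows a direct argument.

\begin{proof}[Proof of Theorem~\ref{thm:separable}]
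The condition on $H$ is clearly necessary. Assume that it holds, and let $g\in F$ have image in $G$ outside $H$. Take $(K,U)$ as in Theorem~\ref{thm:core}, with $U$ containing the edges $1$ and $g$. Then $g\notin K$.

Choose representatives for the finitely many $K$-orbits of vertices of $U$. Let $v=fA$ be one of them; vertices $fB$ are treated in the same way throughout. Put $P_v=f^{-1}Kf\cap A$. By Lemma~\ref{lem:closed}(a), $P_v$ equals $f^{-1}Hf\cap A$, so it is separable in $A$. The edges of $U$ at $v$ are the elements $fpd_i$ with $p\in P_v$, for finitely many $d_i\in A$ lying in distinct cosets $P_vd_i$. Let $\Sigma$ consist of $1$ and the letters of $W^{\pm1}$. There are finite quotients $\bar A,\bar B$ of $A,B$ such that the induced map $\phi:F\to\bar A*\bar B$ is injective on $\Sigma$ and
\begin{equation}\label{eqn:wide}
\phi(d_icd_j^{-1})\in\phi(P_v)\quad\Longrightarrow\quad d_icd_j^{-1}\in P_v
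\end{equation}
for all chosen $v$, all $i,j$, and all $c\in\Sigma\cap A$.

Since $\phi$ is injective on $\Sigma$, the word $\phi(W)$ has length $\ell$, is not a proper power, and has a letter of order two only if $W$ does. So $\bar G=(\bar A*\bar B)/\ncl{\phi(W)^m}$ is an admissible quotient of $G$. We use bars for the objects attached to $\bar G$, and put $\bar K=\phi(K)$ and $\bar U=\phi(U)\subseteq\bar T$.

Let $J\leq K$ be generated by the elements of $K\cap\ker\phi$ that fix a vertex of $U$. Then $J\backslash U$ is a tree, because $J$ is generated by its vertex stabilizers. Suppose that two edges $fpd_i$ and $fp'd_j$ at $v$ have the same image. By~(\ref{eqn:wide}) with $c=1$ we have $i=j$, and then $fp'p^{-1}f^{-1}\in J$ carries one edge to the other. So the map of trees $J\backslash U\to\bar T$ is locally injective, hence injective, and $\bar U=J\backslash U$. In particular $\phi(g)\notin\bar K$: if $\phi(g)=\phi(k')$ with $k'\in K$, then the edges $g,k'$ of $U$ have the same image, and so $g\in Jk'\subseteq K$.

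Next we show that $(\bar K,\bar U)$ is closed. Let $e=fpd_i$ be an edge of $U$ at $v$, and suppose that $\phi(ec)$ is an edge of $\bar U$, where $c\in\Sigma\cap A$. As $\bar U=J\backslash U$, we have $\phi(ec)=\phi(fp'd_j)$ for some $p'$ and $j$. By~(\ref{eqn:wide}), $ec$ is an edge of $U$. Consequently an outer segment in $\bar U$ of a line $\bar\Lambda$ lifts, turn by turn, to a segment $Q$ in $U$. This segment lies on a line $\Lambda$ that $\phi$ maps isomorphically onto $\bar\Lambda$. Pieces of $\bar\Lambda$ lift to pieces of $\Lambda$, because a second line through a piece lifts label by label as well. So $Q$ is an outer segment of $\Lambda$. Hence $r_\Lambda\in K$ and $r_{\bar\Lambda}\in\bar K$.

Suppose that the image of $g$ in $\bar G$ lies in the image $\bar H$ of $H$. Then $\phi(g)=zk'$ with $z\in\bar N$ and $k'\in\bar K$. Both $k'$ and $zk'$ are edges of $\bar U$, so $z\in\bar K$ by Lemma~\ref{lem:closed}(a). This contradicts $\phi(g)\notin\bar K$. So the image of $g$ lies outside the finitely generated subgroup $\bar H$, and by Theorem~\ref{thm:finite} the same holds in a finite quotient of $\bar G$. Thus $H$ is separable.

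Taking $H=1$ shows that $G$ is residually finite. The argument used the separability of the subgroups $P_v$ only, and these are finitely generated. So $G$ is subgroup separable when $A$ and $B$ are. The converse holds because subgroup separability passes to subgroups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyclic}]
All four properties pass to subgroups of finite index, so it is enough to consider $E_n(w^m)=(\Z_n*\Z)/\ncl{W^m}$. If $w$ involves at most one generator, this group is virtually free and the assertions are well known. Otherwise $W$ is conjugate to a word as in~(\ref{eqn:G}). Its letters from $\Z_n$ are the elements $t^{j-i}$, where $i\neq j$ are the subscripts of cyclically consecutive letters of $w$. The product is therefore admissible, and Theorems~\ref{thm:coherent} and~\ref{thm:separable} apply.
\end{proof}

Fisher, Linton and S\'anchez-Peralta~\cite{FLS} prove that the following are equivalent for a finitely generated, virtually RFRS group of rational cohomological dimension at most two: it is coherent; its second $\ell^2$-Betti number is zero; it is virtually free-by-cyclic. Virtually special groups are virtually RFRS~\cite{Agol08}.

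\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Only the last assertion remains. By Euler's formula a $C(7)$ complex admits no reduced spherical diagram, so it is aspherical~\cite{Gersten}. Thus $G$ acts properly on the contractible two-complex $X$ and has rational cohomological dimension at most two. As $G$ is coherent and virtually special, \cite{FLS} applies.
\end{proof}

\section{Relators with Small Exponent}\label{sec:small}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The word $W$ has length $10300$. Its exponents of $b$ form a cyclic sequence of signs, with one run of plus signs of each length $1,\ldots,100$, separated by single minus signs. A subsequence containing two minus signs determines its own position. A subsequence common to $W$ and $W^{-1}$ must alternate, so it has at most five terms. It follows that $W$ is not a proper power, is not conjugate to $W^{-1}$, and has no piece of length $500$ or more. So $W^m$ satisfies $C'(1/6)$ over $\Z_p*\Z_3$ for every $m\geq1$.

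Let $G=\pres{a,b}{a^p,b^3,W^m}$. By small cancellation theory~\cite[V.9]{LS}, $G$ is infinite and hyperbolic, the factors embed, and $W$ has order $m$. By~\cite{MS}, $G$ acts properly and cocompactly on a CAT(0) cube complex, so it is virtually special~\cite{Agol}. The complex $X$ of Section~\ref{sec:structure} again satisfies $C(7)$ and is contractible. Its vertex stabilizers have orders $p$ and $3$, its edge stabilizers are trivial, and its two-cell stabilizers have order $m$. Hence
\[b_2^{(2)}(G)\geq b_2^{(2)}(G)-b_1^{(2)}(G)=\frac1p+\frac13-1+\frac1m .\]
The right side is positive in the stated cases, so $G$ is incoherent by~\cite{FLS}.

Now let $p=2$. Substitute $a=t^3$ and $b=xt^2x^{-1}$ in $W$ to obtain a word $V$. The exponent sum of $t$ in $V$ is $3\cdot5150+2\cdot4950$, a multiple of $6$. So in $\Z_6*\Z$ the element $V$ is a word $w$ in the elements $x_i=t^ixt^{-i}$, and
\[E_6(w^m)=\pres{G,t,x}{t^6,\ a=t^3,\ b=xt^2x^{-1}}.\]
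This is an HNN extension of $G*_{\Z_2}\Z_6$, so it contains $G$ and is incoherent. Coherence passes to finite extensions, so $G_6(w^m)$ is incoherent as well.
\end{proof}

For arbitrary factors, then, coherence is inherited when $m\geq7$ and need not be when $m\leq5$. Without letters of order two, it is inherited when $m\geq4$ and need not be when $m\leq2$. We have not settled the intermediate exponents $6$ and $3$. There a two-cell may carry only six marks, and Lemma~\ref{lem:count} gives no bound. We also have not determined whether subgroup separability is always inherited for $4\leq m\leq6$ in the presence of letters of order two.

\begin{thebibliography}{99}

\bibitem{Agol08} I.~Agol, Criteria for virtual fibering, J. Topol. 1 (2008).

\bibitem{Agol} I.~Agol, The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves and J.~Manning), Doc. Math. 18 (2013).

\bibitem{AGM} I.~Agol, D.~Groves, J.F.~Manning, Residual finiteness, QCERF and fillings of hyperbolic groups, Geom. Topol. 13 (2009).

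\bibitem{BW} W.A.~Bogley, G.~Williams, Coherence, subgroup separability, and metacyclic structures for a class of cyclically presented groups, J. Algebra 480 (2017).

\bibitem{Bowditch} B.H.~Bowditch, Relatively hyperbolic groups, Internat. J. Algebra Comput. 22 (2012).

\bibitem{CoP} D.J.~Collins, J.~Perraud, Cohomology and finite subgroups of small cancellation quotients of free products, Math. Proc. Cambridge Philos. Soc. 97 (1985).

\bibitem{CP} M.~Crochemore, D.~Perrin, Two-way string-matching, J. ACM 38 (1991).

\bibitem{DD} W.~Dicks, M.J.~Dunwoody, Groups Acting on Graphs, Cambridge University Press, 1989.

\bibitem{DH} A.J.~Duncan, J.~Howie, Weinbaum's conjecture on unique subwords of nonperiodic words, Proc. Amer. Math. Soc. 115 (1992).

\bibitem{EN} E.~Einstein, T.~Ng, Relative cubulation of small cancellation free products, preprint, 2021.

\bibitem{FLS} S.P.~Fisher, M.~Linton, P.~S\'anchez-Peralta, Coherent RFRS groups, arXiv:2603.16763.

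\bibitem{Gersten} S.M.~Gersten, Reducible diagrams and equations over groups, in: Essays in Group Theory, Springer, 1987.

\bibitem{HagW} F.~Haglund, D.T.~Wise, Special cube complexes, Geom. Funct. Anal. 17 (2008).

\bibitem{HW} J.~Helfer, D.T.~Wise, Counting cycles in labeled graphs: the nonpositive immersion property for one-relator groups, Int. Math. Res. Not. (2016).

\bibitem{Howie89} J.~Howie, The quotient of a free product of groups by a single high-powered relator. I. Pictures. Fifth and higher powers, Proc. London Math. Soc. 59 (1989).

\bibitem{Howie90} J.~Howie, The quotient of a free product of groups by a single high-powered relator. II. Fourth powers, Proc. London Math. Soc. 61 (1990).

\bibitem{HS} J.~Howie, H.~Short, Coherence and one-relator products of locally indicable groups, arXiv:2001.01627.

\bibitem{Hruska} G.C.~Hruska, Relative hyperbolicity and relative quasiconvexity for countable groups, Algebr. Geom. Topol. 10 (2010).

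\bibitem{HrW} G.C.~Hruska, D.T.~Wise, Finiteness properties of cubulated groups, Compos. Math. 150 (2014).

\bibitem{JL} A.~Jaikin-Zapirain, M.~Linton, On the coherence of one-relator groups and their group algebras, Ann. of Math. 201 (2025).

\bibitem{JLS} A.~Jaikin-Zapirain, M.~Linton, P.~S\'anchez-Peralta, Group pairs, coherence and Farrell--Jones Conjecture for $K_0$, arXiv:2510.23518.

\bibitem{LaW} J.~Lauer, D.T.~Wise, Cubulating one-relator groups with torsion, Math. Proc. Cambridge Philos. Soc. 155 (2013).

\bibitem{Linton} M.~Linton, The geometry of subgroups of mapping tori of free groups, preprint, 2025.

\bibitem{LW17} L.~Louder, H.~Wilton, Stackings and the $W$-cycles conjecture, Canad. Math. Bull. 60 (2017).

\bibitem{LW20} L.~Louder, H.~Wilton, One-relator groups with torsion are coherent, Math. Res. Lett. 27 (2020).

\bibitem{Lueck} W.~L\"uck, $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory, Springer, 2002.

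\bibitem{LS} R.C.~Lyndon, P.E.~Schupp, Combinatorial Group Theory, Springer, 1977.

\bibitem{MMP} J.F.~Manning, E.~Mart\'inez-Pedroza, Separation of relatively quasiconvex subgroups, Pacific J. Math. 244 (2010).

\bibitem{MS} A.~Martin, M.~Steenbock, A combination theorem for cubulation in small cancellation theory over free products, Ann. Inst. Fourier 67 (2017).

\bibitem{MPW} E.~Mart\'inez-Pedroza, D.T.~Wise, Local quasiconvexity of groups acting on small cancellation complexes, J. Pure Appl. Algebra 215 (2011).

\bibitem{MPWfine} E.~Mart\'inez-Pedroza, D.T.~Wise, Relative quasiconvexity using fine hyperbolic graphs, Algebr. Geom. Topol. 11 (2011).

\bibitem{MW02} J.P.~McCammond, D.T.~Wise, Fans and ladders in small cancellation theory, Proc. London Math. Soc. 84 (2002).

\bibitem{MW05} J.P.~McCammond, D.T.~Wise, Coherence, local quasiconvexity, and the perimeter of 2-complexes, Geom. Funct. Anal. 15 (2005).

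\bibitem{Osin} D.V.~Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, Mem. Amer. Math. Soc. 179 (2006).

\bibitem{Sageev} M.~Sageev, Codimension-1 subgroups and splittings of groups, J. Algebra 189 (1997).

\bibitem{Stucky} B.~Stucky, Cubulating one-relator products with torsion, arXiv:1812.09588.

\bibitem{Wise04} D.T.~Wise, Cubulating small cancellation groups, Geom. Funct. Anal. 14 (2004).

\bibitem{Wise22} D.T.~Wise, Coherence, local indicability and nonpositive immersions, J. Inst. Math. Jussieu 21 (2022).

\end{thebibliography}
\end{document}
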